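\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\oM}{\overline{\mathcal M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

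\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}[definition]{Remark}

\begin{document}
\title[The leaves of the small foliation]{The leaves of the small foliation and the elliptic Calogero-Moser system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grushevsky and Krichever showed that a dense collection of leaves of the foliation of $\calM_{g,1}$ defined by two real-normalized differentials consists of spectral curves of the elliptic Calogero-Moser system. We classify all leaves of this foliation and their closures. Every leaf is irreducible of dimension $g-1$ and is determined by its periods. The Calogero-Moser loci of fixed degree over a fixed elliptic curve are single leaves, and they are the only closed ones. We also show that singular leaves exist in every genus $g\ge2$.
\end{abstract}

\maketitle

\section*{Introduction}
A Riemann surface $C$ of genus $g\ge2$ with a marked point $p$ carries a real two-dimensional space of differentials that have real periods and no singularity other than a double pole at $p$. Holding these periods fixed partitions $\calM_{g,1}$ into the leaves of the {\em small foliation} of Grushevsky and Krichever. The main theorem of \cite{grkr}, which builds on \cite{kr-cm}, identifies the curves for which this space has a basis with integer periods with the normalized spectral curves of the elliptic Calogero-Moser system. Thus a dense collection of leaves is algebraic. That theorem does not say how many leaves a Calogero-Moser locus contains, and it does not describe the other leaves. A conjecture recorded in \cite[Section 1]{grkr} predicts that all leaves are smooth and of the same dimension.

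In this paper we determine all the leaves. We find exactly which periods occur, and show that the curves with given periods form one irreducible leaf of dimension $g-1$ (theorem \ref{thm:main}). In particular, for every elliptic curve and every $N\ge g$ the Calogero-Moser locus of degree $N$ is a single leaf. We then compute the closure of every leaf: the Calogero-Moser loci are the only closed leaves and the only algebraic ones, and the foliation is ergodic (theorem \ref{thm:closure}). The dimension part of the conjecture is thus true. The smoothness part is false in every genus (theorem \ref{thm:sing}).

Treibich and Verdier \cite{tv} realized the spectral curves on a ruled surface over the elliptic curve. Chang, Chen and Zahariuc \cite{ccz} described the singularities of general members of the corresponding Severi varieties, for a general elliptic curve. Our main theorem gives the irreducible components of these varieties (corollary \ref{cor:severi}). For the foliation defined by one real-normalized differential see \cite{grkrwhitham}, \cite{kls}.

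Our overall plan is the one that Calsamiglia, Deroin and Francaviglia \cite{cdf} used for holomorphic differentials: move every leaf to the boundary, connect the boundary points by symplectic linear algebra, and apply Kapovich's description \cite{kap} of orbit closures. We also use their treatment of genus two, which follows McMullen \cite{mcm}. Their first step uses surgeries on a flat surface, which do not control the periods of a second differential. We use instead a maximum principle, as in the proof of Diaz' theorem in \cite{grkrwhitham}, but apply it to a different function. The Bergman metric on the cotangent line at $p$ is flat along the leaves, while this line bundle is nef and big on $\oM_{g,1}$. Comparing the two facts by means of $q$-convexity \cite{ag} forces every leaf to degenerate to a rational curve with $g$ elliptic tails.

\section{Real-normalized differentials and the period map}
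We fix $H=\ZZ^{2g}$ with a symplectic form $\langle\ ,\ \rangle$ and a symplectic basis $a_i,b_i$, and put $\Gamma=\Sp(H)$. A {\em marking} of $C$ is a symplectic isomorphism $H\to H_1(C,\ZZ)$. Marked pointed curves form a complex manifold $\calT$ of dimension $3g-2$, and $\calM_{g,1}=\calT/\Gamma$. We assume $g\ge2$, but this section also applies to $g=1$, and will be used for elliptic tails.

\begin{definition}
A {\em character} is a homomorphism $\chi:H\to\CC$. We put $[u,v]:=\Im\bigl(\overline{\chi(u)}\chi(v)\bigr)$. The {\em area} of a unimodular sublattice $V\subset H$ with symplectic basis $e_i,f_i$ is $A(V):=\sum[e_i,f_i]$. We write $A(\chi)=A(H)$, and consider only characters with $A(\chi)>0$. If $\chi(H)$ is a lattice in $\CC$, the {\em degree} $\deg\chi$ is $A(\chi)$ divided by its covolume. Otherwise $\rk\chi(H)\ge3$, and we put $\deg\chi=\infty$.
\end{definition}

Given a local coordinate $z$ at $p$, let $\Psi$ and $\Psi'$ be the unique differentials with real periods that are holomorphic away from $p$ and have singular parts $dz/z^2$ and $i\,dz/z^2$, see \cite{grkr}. We put
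$$
\omega:=\Psi'-i\Psi,\qquad \eta:=\Psi'+i\Psi.
$$
Then $\omega$ is holomorphic, $\eta$ has a double pole at $p$, and the periods of $\eta$ are conjugate to those of $\omega$. Since $\eta$ cannot be exact, the periods of $\omega$ form a character of area $\|\omega\|^2:=\frac i2\int\omega\wedge\overline\omega>0$. A change of $z$ multiplies $\omega$ by a constant.

\begin{definition}
Let $\calP$ be the space of characters of positive area modulo $\CC^*$. The periods of $\omega$ define the real-analytic {\em period map} $\Per:\calT\to\calP$. We denote by $\calF_\chi$ its fiber over the class of $\chi$. The {\em leaves} of the small foliation are the images in $\calM_{g,1}$ of the connected components of the fibers.
\end{definition}

Let $\omega_1,\ldots,\omega_g$ be the holomorphic differentials dual to the $a$-cycles, $\Omega$ their period matrix, $Y=\Im\Omega$, and $U=(\omega_i(p))\ne0$. For a character $\chi$ we put
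$$
x:=(\chi(a_i)),\quad y:=(\chi(b_i)),\quad Z:=\overline y-\Omega\overline x,\quad \omega_\chi:=\sum x_i\omega_i.
$$

\begin{lm}\label{lm:eq}
The fiber $\calF_\chi$ is given by the equations
\begin{equation}\label{eq}
y=\Omega x,\qquad Z\in\CC U.
\end{equation}
On $\calF_\chi$ we have $Z=-2iY\overline x\ne0$. If $A(\chi)=1$, then on $\calF_\chi$, for any norm on $T_p^*C$,
\begin{equation}\label{bergman}
|\omega_\chi(p)|=\rho:=\max\{|\alpha(p)|:\ \alpha\in H^0(K_C),\ \|\alpha\|=1\}.
\end{equation}
\end{lm}
\begin{proof}
By the bilinear relations, \eqref{eq} says that $\chi$ is represented by an element of $H^0(K_C)$, and $\overline\chi$ by an element of $H^0(K_C+2p)$. Thus the periods of $\omega$ satisfy \eqref{eq}. The first equation gives $Z=-2iY\overline x$, so the solutions $\chi$ for a given curve form the single line $x\in\CC Y^{-1}\overline U$. As $\|\sum c_i\omega_i\|^2=\overline c^{\,t}Yc$, this line is the case of equality in the Cauchy--Schwarz inequality for $\sum c_iU_i$, which gives \eqref{bergman}.
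\end{proof}

Thus $\calF_\chi$ is a closed analytic subset of $\calT$, locally cut out by $2g-1$ equations, and all its components have dimension at least $g-1$. We call a point {\em regular} if these equations have independent differentials there, and denote the regular locus by $\calF_\chi^{\rm reg}$. For $g=1$ the fiber is the single regular point $\Omega=y/x$.

\section{The classification of leaves}
\begin{definition}
We denote by $\calS_\chi\subset\calM_{g,1}$ the image of $\calF_\chi$. It is a union of leaves, and depends only on the class of $\chi$ in $\calP/\Gamma$. We denote by $r(C,p)$ the rank of the group of differentials in $H^0(K_C+2p)$ with integer periods.
\end{definition}
This group consists of the real linear combinations of $\Psi$ and $\Psi'$ with integer periods. So $r=2$, $1$ or $0$ according as the closure of $\chi(H)$ is a lattice, is isomorphic to $\RR\times\ZZ$, or is $\CC$. The Calogero-Moser locus of \cite{grkr} is the locus $r=2$. Its subset $\calK_{g,N}^\tau$ is the locus where $\chi(H)$ is homothetic to $\ZZ+\tau\ZZ$ and $\deg\chi=N$. Our main result is the following.

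\begin{thm}\label{thm:main}
Let $g\ge2$. The locus $\calS_\chi$ is non-empty if and only if $\deg\chi\ge g$. In that case it is the image of an irreducible analytic subset of $\calT$ of dimension $g-1$, and is a single leaf. The leaves thus correspond bijectively to the classes in $\calP/\Gamma$ of characters of degree at least $g$. In particular, for every $\tau$ and every $N\ge g$ the locus $\calK_{g,N}^\tau$ is a single irreducible leaf.
\end{thm}

To translate this to spectral curves, let $E=\CC/\Lambda$. Let $S\to E$ be the ruled surface obtained by adding the section $k=\infty$ to the quotient of $\CC^2_{z,k}$ by the translations $(\lambda,\overline\lambda)$, $\lambda\in\Lambda$. The spectral curves of the $N$-particle system on $E$ are the integral curves in $S$ of degree $N$ over $E$ that meet this section only once, transversally, over $z=0$, see \cite{tv}.

\begin{cor}\label{cor:severi}
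For every $E$ and $g\ge2$, the variety of $N$-particle spectral curves of geometric genus $g$ has one irreducible component for each sublattice $\Lambda'\subset\Lambda$ whose index $d$ satisfies $d\mid N$ and $d\le N/g$, and no others. Each component has dimension $g$.
\end{cor}
Here $\Lambda'$ is the lattice of periods of $dz$, and the normalized curve has $\deg\chi=N/d$. The identification in \cite{grkr} is to be read for the component with $d=1$.

For $\Phi\in H^0(K_C+2p)$ with real periods, let $\|\Phi\|$ be the norm of the holomorphic differential whose periods have the periods of $\Phi$ as their imaginary parts.

\begin{thm}\label{thm:closure}
The closure in $\calM_{g,1}$ of the leaf through $(C,p)$ is as follows.
\begin{enumerate}
\item If $r=2$, the leaf is closed, and is one of the loci $\calK_{g,N}^\tau$.
\item If $r=1$, let $\Phi$ generate the group of differentials with integer periods. The closure consists of all $(C',p')$ that carry a differential $\Phi'\in H^0(K_{C'}+2p')$ whose periods generate $\ZZ$ and such that $\|\Phi'\|=\|\Phi\|$.
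\item If $r=0$, the leaf is dense, unless $g=2$ and $\omega$ is an eigenform for real multiplication by a quadratic order. In that case the closure is the locus where $\omega$ is an eigenform for the same order.
\end{enumerate}
The loci $\calK_{g,N}^\tau$ are the only closed leaves and the only algebraic leaves. Every Borel union of leaves has zero or full Lebesgue measure.
\end{thm}

The relation between smoothness of the leaves and the common zeroes of $\Psi$ and $\Psi'$ goes back to \cite{grkrfol}. Knowing the dimension of the leaves, we obtain an exact criterion.

\begin{thm}\label{thm:sing}
Let $D$ be the divisor of common zeroes of $\Psi$ and $\Psi'$. The Zariski tangent space to the reduced analytic space $\calF_\chi$ at $(C,p)$ has dimension $g-1+h^0(D-2p)$. For the curve $\mu^2=\lambda^{2g+1}+1$ with $p=\infty$ this dimension is $2g-2$, so singular leaves exist for every $g\ge2$.
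\end{thm}
This is not an orbifold effect: the corresponding leaf in the manifold of pointed curves with a $1$-jet, used in \cite{grkr}, is locally isomorphic to $\calF_\chi$.

\section{Leaves near curves of compact type}
\begin{definition}
Let $\Sigma\subset\oM_{g,1}$ be the closed locus where $p$ lies on a smooth rational component $R$ all of whose nodes are separating. Such a curve has $m\ge2$ connected {\em tails} of arithmetic genera $g_1,\ldots,g_m$, attached at points $k_1,\ldots,k_m$ of the affine line $R\setminus\{p\}$. We denote by $\Sigma_g\subset\Sigma$ the locus where $m=g$, and by $\calT^c\supset\calT$ the manifold of marked pointed stable curves of compact type.
\end{definition}

We need the standard first-order behavior of normalized differentials, see \cite{yamada}. Consider a stable curve formed by a tree of rational components containing $p$ and by tails $(C_i,p_i)$, each of which is smooth of positive genus or is a nodal cubic. Choose a symplectic basis adapted to the tails, taking the vanishing cycle of a nodal tail as its $a$-cycle. Superscripts will denote the corresponding blocks of vectors and matrices. On the deformation space of the curve, let $t_i$ be the smoothing parameter of the node $p_i$, and let $T_i$ be the product of the smoothing parameters of the nodes on the path from $p$ to $C_i$.

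\begin{lm}\label{lm:plumb}
We have $U^{(i)}=T_iu^{(i)}$, where $u^{(i)}$ is holomorphic and is a non-zero multiple of $U(C_i,p_i)$ on the locus where no separating node is smoothed. For $i\ne j$ the block $\Omega^{(ij)}$ is holomorphic and divisible by $t_it_j$. The block $\Omega^{(ii)}$ restricts on $t_i=0$ to the period matrix of the tail, and for a nodal tail $\exp(2\pi\sqrt{-1}\,\Omega^{(ii)})$ is a smoothing parameter for its node.
\end{lm}
\begin{proof}
The normalized differentials form a holomorphic frame of the Hodge bundle. When a separating node persists, those belonging to one side vanish identically on the other, which gives the divisibility. At a node $zw=t$ a differential with leading term $c\,dz$ has leading term $-ct\,dw/w^2$ on the other side. On a rational component a differential with a single double pole has no zeroes, so this computation can be repeated along the path to $p$. The last statement is the usual logarithmic asymptotics of the period matrix.
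\end{proof}

\begin{definition}
An orthogonal decomposition $\calD$ of $H$ into unimodular sublattices $V_1,\ldots,V_m$, $m\ge2$, is {\em positive} if all $A(V_i)>0$. It is a {\em splitting} if it is positive and $m=g$. For a positive decomposition we denote by
$$
B_\calD:=\calM_{0,m+1}\times\prod\calF^{\rm reg}_{\chi|V_i}\subset\calT^c
$$
the locus of curves in $\Sigma$ whose $i$'th tail is marked by $V_i$ and lies in $\calF^{\rm reg}_{\chi|V_i}$.
\end{definition}

\begin{lm}\label{lm:end}
Every $b\in B_\calD$ has a neighborhood $O\subset\calT^c$ such that $O\cap\calF_\chi$ is a non-empty connected subset of $\calF_\chi^{\rm reg}$, whose closure contains a neighborhood of $b$ in $B_\calD$.
\end{lm}
\begin{proof}
Substitute $t_i=sv_i$, and write the second condition in \eqref{eq} as $U=sZ$. By lemma \ref{lm:plumb} we obtain the holomorphic system
\begin{equation}\label{blown}
y=\Omega x,\qquad Z^{(i)}=v_iu^{(i)}.
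\end{equation}
For $s=0$ it decouples into the equations \eqref{eq} for the tails, and each tail determines its $v_i\ne0$. As the tails are regular, the system has maximal rank even when $s$ and the point of $\calM_{0,m+1}$ are held fixed. Its solutions near $b$ thus form a manifold on which $s$ is one of the coordinates. The locus $s=0$ is a neighborhood of $b$ in $B_\calD$, and the solutions with $s\ne0$ are regular points of $\calF_\chi$.

Conversely, a point of $\calF_\chi$ near $b$ satisfies $U=sZ$ for a unique $s\ne0$. Then $v_i=t_i/s$ satisfy \eqref{blown}. Hence the $v_i$ are close to their values at $b$, and $s$ is small.
\end{proof}

If $B_\calD$ is non-empty and connected, there is therefore a unique irreducible component $L(\calD)$ of $\calF_\chi$ whose closure meets $B_\calD$. It contains regular points. This applies to every splitting, since then $B_\calD\cong\calM_{0,g+1}$.

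The next lemma needs estimates that are uniform in $\chi$, because a leaf may return to a neighborhood of a boundary point with a different marking each time.

\begin{lm}\label{lm:capture}
Let $L$ be an irreducible component of $\calF_\chi$. If the closure of the image of $L$ in $\oM_{g,1}$ meets $\Sigma_g$, then $L=L(\calD)$ for some splitting $\calD$.
\end{lm}
\begin{proof}
Let $X_0\in\Sigma_g$ lie in this closure. By lemma \ref{lm:plumb}, the smooth curves near $X_0$, with an adapted marking, are parameterized by a domain $\calU$ with the following coordinates:
\begin{itemize}
\item $k$ in a ball in $\calM_{0,g+1}$;
\item $\tau_i:=\Omega_{ii}$ in a small disc if the $i$'th tail of $X_0$ is smooth, and in a half-plane $\Im\tau_i>{\rm const}$ if it is nodal;
\item $t_i:=U_i$ in a small punctured disc.
\end{itemize}
On $\calU$ we have $\Omega_{ij}=O(|t_it_j|)$ for $i\ne j$, and $Y_i:=\Im\tau_i$ is bounded below by a positive constant. All implied constants below depend only on $\calU$.

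Consider a point of $\calF_\chi\cap\calU$, for any $\chi$. By lemma \ref{lm:eq}, $Y\overline x=ct$ for some $c\ne0$. The numbers $\xi_i:=Y_i\overline x_i/(ct_i)$ satisfy
$$
\xi_i+\sum_{j\ne i}\frac{t_j\Im\Omega_{ij}}{t_iY_j}\,\xi_j=1,
$$
and the coefficients in the sum are $O(|t|^2)$. After shrinking the punctured discs we get $\xi_i=1+O(|t|^2)$. In particular $x_i\ne0$, and the equation $y=\Omega x$ gives
$$
\Bigl|\frac{y_i}{x_i}-\tau_i\Bigr|\le\sum_{j\ne i}|\Omega_{ij}|\,\Bigl|\frac{\xi_jt_jY_i}{\xi_it_iY_j}\Bigr|=O(|t|^2)\,Y_i.
$$
So $y_i/x_i\in\HH$, and the sublattices $\ZZ a_i+\ZZ b_i$ form a splitting $\calD$. Moreover, $\tau_i$ is at hyperbolic distance $O(|t|^2)$ from $y_i/x_i$. Since $|ct_i|=Y_i|x_i|/|\xi_i|$, each ratio $|t_i/t_j|$ is within a factor of $2$ of a constant depending only on $\chi$.

Translating $L$ and $\chi$ by an element of $\Gamma$, we may assume that $L\cap\calU$ has a point $X_1$ as close to $X_0$ as we wish. Fixing $k$ imposes $g-2$ conditions, so $L\cap\calU\cap\{k=k(X_1)\}$ has an irreducible component $L'$ of positive dimension through $X_1$. On the subset $L''\subset L'$ where $|t_1|\le|t_1(X_1)|$ we have $|t_i|\le4|t_i(X_1)|$, and $\tau_i$ stays in a compact subset of its domain.

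If $|t_1|$ were bounded away from zero on $L'$, then $L''$ would be compact, and $|t_1|$ would attain a non-zero minimum on $L'$. Then $t_1$ would be constant, and $L'=L''$ would be a compact analytic set of positive dimension in a domain of $\CC^{3g-2}$, which is impossible. Thus $L'$ contains a sequence with $t\to0$ and $\tau_i\to y_i/x_i$. It converges to a point of $B_\calD$, so $L=L(\calD)$.
\end{proof}

\section{The maximum principle}
Let $\overline M\to\oM_{g,1}$ be a finite cover by a smooth projective variety, unramified over $\calM_{g,1}$, see \cite{bp}. We denote by $M$ the preimage of $\calM_{g,1}$, by $\partial$ the boundary divisor, and keep the notation $\Sigma,\Sigma_g$ for the reduced preimages. Let $\psi$ be the line bundle with fiber $T_p^*C$. The curvature of a metric is $-dd^c\log|s|$ for a local frame $s$, and we view real $(1,1)$-forms as hermitian forms.

\begin{lm}\label{lm:metric}
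Let $\beta$ be a K\"ahler form on $\overline M$, and let $Q\subset\Sigma\setminus\Sigma_g$ be compact. There is a smooth metric on $\psi$ whose curvature $\Theta$ satisfies, at every point of a neighborhood of $Q$, the inequality $\Theta<\beta$ on a tangent subspace of codimension at most $g-3$.
\end{lm}
\begin{proof}
For $g=2$ the set $Q$ is empty, so let $g\ge3$. On $\oM_{0,m+1}$ the difference $k_i-k_l$ is a regular section of $\psi$: it is the value at $p$ of the differential with residues $\pm1$ at the two points. Normalizing by $\sum g_ik_i=0$, we obtain sections $P_j:=\sum g_ik_i^j$ of $\psi^j$ on each closed stratum of $\Sigma$, and they agree on intersections. In the orbifold charts of $\oM_{g,1}$ the locus $\Sigma$ is a union of coordinate subspaces, so the $P_j$ extend locally to holomorphic sections. If $P_2=\ldots=P_{g-1}=0$, then $\prod(k-k_i)^{g_i}=k^g-c$. Here $c\ne0$ because $m\ge2$, and hence $m=g$. Thus these $g-2$ sections have no common zero on $Q$.

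Cover $Q$ by finitely many open sets $O_\nu$ on which the $P_j$ have extensions $P_{j\nu}$ without common zeroes, and the ideal of $\Sigma$ has generators $r_{\nu l}$. The condition $\sum_j|P_{j\nu}|^{2g!/j}=1$ defines a metric $h_\nu$ on $\psi|_{O_\nu}$. Its curvature $\Theta_\nu$ is pulled back from $\PP^{g-3}$, so it vanishes on a subspace of codimension at most $g-3$. Let $\theta_\nu$ be a subordinate partition of unity near $Q$. Near $Q$ we define
$$
h:=\exp\Bigl(c_0\sum_{\nu,l}\theta_\nu|r_{\nu l}|^2\Bigr)\prod_\nu h_\nu^{\theta_\nu},
$$
and extend $h$ arbitrarily to $\overline M$. The differences $P_{j\nu}-P_{j\mu}$ lie in the ideal of $\Sigma$. So near a point of $Q\cap O_\mu$ the function $\log(h_\nu/h_\mu)$ has the form $\Re\sum_lq_lr_{\mu l}$, with $q_l$ smooth. Put $|\xi|_\Sigma^2=\sum\theta_\nu|dr_{\nu l}(\xi)|^2$. At the points of $Q$ we get
$$
\Theta(\xi)\le\Theta_\mu(\xi)+c_1|\xi|_\beta|\xi|_\Sigma-c_2c_0|\xi|_\Sigma^2,
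$$
with $c_1,c_2>0$ locally uniform and independent of $c_0$. For $c_0$ large this is at most $\Theta_\mu(\xi)+\frac12\beta(\xi)$. The assertion thus holds on $Q$, and by continuity near $Q$.
\end{proof}

\begin{prop}\label{prop:max}
For every irreducible component $L$ of $\calF_\chi$, the closure of the image of $L$ in $\oM_{g,1}$ meets $\Sigma_g$.
\end{prop}
\begin{proof}
Let $\widetilde L\subset M$ be the preimage of the image of $L$, and $\overline L$ its closure in $\overline M$. Suppose that $Q:=\overline L\cap\Sigma$ is disjoint from $\Sigma_g$. We construct a function that attains a maximum on $\overline L\cap M$, and show that its Levi form does not allow this.

By \cite[Theorem 0.4]{keel}, $\psi$ is nef and big, and all subvarieties $W$ with $\psi^{\dim W}\cdot W=0$ lie in the boundary. By Nakamaye's theorem \cite{nak}, the union of these subvarieties is the stable base locus of $\psi$ minus a small ample class. So there are an integer $n>0$, an ample bundle $\calA$, and sections $s_j$ of $\psi^n\otimes\calA^{-1}$ with no common zero in $M$. Fix a metric on $\calA$ with positive curvature $3n\beta$. Give $\psi$ the metric of lemma \ref{lm:metric}, and let $O$ be the open neighborhood of $Q$ provided by that lemma. The function $f_0:=\frac1{2n}\log\sum|s_j|^2$ is smooth and bounded above on $M$, and $dd^cf_0\ge3\beta-\Theta$.

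Let $\sigma$ be the canonical section of ${\mathcal O}(\partial)$. Choose a metric on this bundle with $|\sigma|<1/2$ and curvature $\theta$, and choose $\epsilon>0$ with $\pm2\epsilon\theta\le\beta$. With $\rho$ as in \eqref{bergman}, put
$$
f_1:=-\log\rho+\epsilon\log|\sigma|.
$$
This function is bounded above near every point of $\overline M\setminus\Sigma$. Indeed, such a curve has a section of its dualizing sheaf that is non-zero at $p$. If the component containing $p$ has positive geometric genus, take a holomorphic differential on it. Otherwise this component lies on a cycle of the dual graph, and we take the differential with residues $\pm1$ along the cycle. A local holomorphic extension $\alpha$ of this section satisfies $\|\alpha\|^2=O(|\log|\sigma||)$, so $\rho^{-2}=O(|\log|\sigma||)$.

The compact set $\overline L\setminus O$ is disjoint from $\Sigma$, so $f_1\le c$ on $(\overline L\setminus O)\cap M$ for some $c$. Choose a smooth function $\varphi$ on $\RR$, bounded above, with $0\le\varphi'\le1$ and $\varphi(t)=t$ for $t\le c+1$. The function
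$$
F:=f_0+\epsilon\log|\sigma|+\varphi(f_1)
$$
tends to $-\infty$ at $\partial$. It thus attains its maximum on $\overline L\cap M$ at some point $X_\infty$.

Take a coordinate ball $B\subset M$ centered at $X_\infty$, and identify it with an open subset of $\calT$ by choosing a marking. Take points $X_j\in\widetilde L$ converging to $X_\infty$. Each lies on a $\Gamma$-translate $L_j\subset\calF_{\chi_j}$ of $L$. By continuity of $\Per$ we may assume that $A(\chi_j)=1$ and $\chi_j\to\chi_\infty$, with $X_\infty\in\calF_{\chi_\infty}$. For $j\le\infty$ define $f_{1,j}$ and $F_j$ on $B$ by replacing $\rho$ with $|\omega_{\chi_j}(p)|$. After shrinking $B$, we have $F_j\to F_\infty$ in $C^2(\overline B)$. By \eqref{bergman}, $F_j=F$ on $L_j$, and $f_{1,\infty}(X_\infty)=f_1(X_\infty)$.

Since $\omega_{\chi_\infty}(p)$ is a holomorphic section of $\psi$ without zeroes on $B$, we have $dd^cf_{1,\infty}=\Theta-\epsilon\theta$. Hence
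$$
dd^cF_\infty\ge2\beta-(1-\varphi')\Theta+\varphi''\,df_{1,\infty}\wedge d^cf_{1,\infty}.
$$
If $X_\infty\notin O$, then $\varphi'=1$ and $\varphi''=0$ there, and this form is positive definite. If $X_\infty\in O$, it is positive on the intersection of the subspace of lemma \ref{lm:metric} with the kernel of the $(1,0)$-part of $df_{1,\infty}$. In both cases it is positive at $X_\infty$ on a linear subspace $T$ of codimension $g-2$.

Shrink $B$ so that, for some $\delta>0$ and all large $j$, the function $F_j-\delta|X-X_\infty|^2$ is plurisubharmonic on all translates of $T$ in $B$. The analytic set $L_j\cap(X_j+T)$ has positive dimension at $X_j$, because $\dim L\ge g-1$. Applying the maximum principle to it, and using $F_j=F\le F(X_\infty)$ on $L_j$, we get
$$
F(X_j)-\delta|X_j-X_\infty|^2\le F(X_\infty)-\delta\,({\rm radius\ of\ }B)^2.
$$
For $j\to\infty$ this is a contradiction.
\end{proof}

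Together with lemma \ref{lm:capture} this gives
\begin{cor}\label{cor:comp}
Every irreducible component of $\calF_\chi$ is of the form $L(\calD)$ for a splitting $\calD$. It has dimension $g-1$, and its regular points are dense in it.
\end{cor}

\section{Splittings of a character}
It remains to compare the components $L(\calD)$ for different splittings. We start with genus two.

\begin{prop}\label{prop:two}
If $g=2$ and $\deg\chi\ge2$, then $\calF_\chi$ is non-empty and irreducible.
\end{prop}
\begin{proof}
The equation $y=\Omega x$ cuts out a convex open subset $\mathfrak H$ of a complex line in the Siegel space. It is non-empty, because $\Sp(4,\RR)$ acts transitively on the characters of a given positive area. Let $\mathfrak H^\circ$ be its subset of Jacobians. This is the complement of the analytic subset of products, so it is connected or empty.

Over a point of $\mathfrak H^\circ$, the second condition in \eqref{eq} says that $p$ lies in a given fiber of the canonical map $C\to\PP^1$. The element $-1\in\Gamma$ acts on $\calT$ by the hyperelliptic involution on $p$. So $\calF_\chi\to\mathfrak H^\circ$ is proper and surjective, and its fibers are the orbits of $\pm1$. Hence $\pm1$ acts transitively on the irreducible components. But each component is some $L(\calD)$, and $-1$ preserves $\calD$ and the class of $\chi$. There is thus at most one component.

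If $\mathfrak H^\circ$ were empty, a point of $\mathfrak H$ would give a decomposition $H=V_1\oplus V_2$ in which each $\chi|V_i$ is zero or has positive area. If one of them were zero, the degree would be $1$. So this would be a splitting, and $\calF_\chi$ would be non-empty by lemma \ref{lm:end}.
\end{proof}

\begin{definition}
Two splittings differ by a {\em move} if they have at least $g-2$ summands in common. They are {\em equivalent} if they are connected by a chain of moves.
\end{definition}

\begin{prop}\label{prop:move}
Equivalent splittings define the same component of $\calF_\chi$.
\end{prop}
\begin{proof}
By proposition \ref{prop:two} we may assume $g\ge3$. Let $\calD=\{V_1,\ldots,V_g\}$, $W=V_1\oplus V_2$, and $\calD_W=\{W,V_3,\ldots,V_g\}$. By proposition \ref{prop:two} and corollary \ref{cor:comp}, $\calF^{\rm reg}_{\chi|W}$ is non-empty and connected, so $L(\calD_W)$ is defined. It suffices to show that $L(\calD)=L(\calD_W)$.

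Consider a point of $\calT^c$ with $g$ elliptic tails of moduli $y_i/x_i$. The tails $3,\ldots,g$ are attached to the rational component containing $p$. The tails $1,2$ are attached to a second rational component, which meets the first in a node with smoothing parameter $t_0$. By lemma \ref{lm:plumb}, $U=(t_0t_1u_1,t_0t_2u_2,t_3u_3,\ldots,t_gu_g)$, and all $u_i$ and $Z_i$ are non-zero at this point. On smooth curves \eqref{eq} becomes
$$
y=\Omega x,\qquad t_2=t_1\frac{u_1Z_2}{u_2Z_1},\qquad t_i=t_0t_1\frac{u_1Z_i}{u_iZ_1}\quad(i\ge3).
$$
By the implicit function theorem, these equations express $t_2,\ldots,t_g$ and the moduli of the tails in terms of $t_0$, $t_1$ and the point of $\calM_{0,g}$. Thus near this point $\calF_\chi$ is the connected manifold $t_0t_1\ne0$. Its boundary points with $t_1=0\ne t_0$ lie in $B_\calD$. Those with $t_0=0\ne t_1$ have a genus two tail in $\calF_{\chi|W}$, which is regular for small $t_1$ by lemma \ref{lm:end}, so they lie in $B_{\calD_W}$.
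\end{proof}

The rest of this section is linear algebra. Let $V=\ZZ e+\ZZ f$ with $\langle e,f\rangle=1$, and let $W=V^\perp$. For $v\in W$ we put
$$
V_v:=\ZZ e+\ZZ(f+v),\qquad j_v(w):=w+\langle v,w\rangle e,\qquad W_v:=j_v(W)=V_v^\perp.
$$
The {\em shear by $v$} is the element of $\Gamma$ that fixes $e$, sends $f$ to $f+v$, and equals $j_v$ on $W$. The $V_v$ are all the unimodular sublattices of rank two containing $e$, and $A(V_v)=A(V)+[e,v]$. If $V$ is a summand of a splitting and $v$ lies in another summand $V_2$, the shear changes only these two summands. It is thus a move, provided that $A(V)+[e,v]$ and $A(V_2)-[e,v]$ are positive.

\begin{lm}\label{lm:lattice}
The characters of degree $N$ whose image is a given lattice $\Lambda$ form one $\Gamma$-orbit. Such a character has a splitting if and only if $N\ge g$, and its stabilizer in $\Gamma$ acts transitively on the equivalence classes of splittings.
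\end{lm}
\begin{proof}
The first statement is classical. The coordinates of $\chi$ in a positive basis of $\Lambda$ are $\langle u,\cdot\rangle$ and $\langle v,\cdot\rangle$, where $u,v$ span a primitive sublattice and $\langle u,v\rangle=N$. We may assume $u=a_1$ and $v=Nb_1+ca_1+da_2$, with $\gcd(N,d)=1$. Take $e=a_1$ and $f=b_1$. The shear by $b_2$ makes the $W$-component of $v$ primitive, so we may assume $d=1$. The shear by $cb_2$, followed by an element of $\Sp(W)$, then gives $v=Nb_1+a_2$.

A splitting determines lattices $\Lambda_i=\chi(V_i)$ with $\sum\Lambda_i=\Lambda$ and $\sum[\Lambda:\Lambda_i]=N$, and these determine the character with its splitting up to $\Gamma$. Such lattices exist exactly when $N\ge g$.

By the first statement for $g=2$, a move can replace two of the $\Lambda_i$ by any two lattices with the same sum and the same total covolume. Replacing $\Lambda_1$ successively by $\Lambda_1+\Lambda_i$, we reach $\Lambda_1=\Lambda$. Moves involving $V_1$ can now replace any other $\Lambda_i$ by any sublattice of the same index. If two of the $\Lambda_i$ differ from $\Lambda$, we can thus arrange that their sum is $\Lambda$, and then make one of them equal to $\Lambda$. We end with $\Lambda,\ldots,\Lambda,\Lambda'$, where $\Lambda'$ is a prescribed sublattice of index $N-g+1$.
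\end{proof}

For characters of infinite degree we use genericity. We say that a property holds for {\em generic} $w\in\ZZ^n$ if it holds outside a proper algebraic subset of $\RR^n$. Two elementary facts will be used repeatedly.

(G1) If $\ell_1,\ldots,\ell_s$ are real polynomials, the rank of the group generated by the numbers $\ell_i(w)$ is maximal for generic $w\in\ZZ^n$. Indeed, after expanding the coefficients in a basis over $\QQ$, it is the rank of a matrix of rational polynomials.

(G2) If $\ell:\ZZ^n\to\RR$ is a homomorphism with dense image, the preimage of any open interval is Zariski dense. Indeed, the vectors with arbitrarily small $|\ell|$ generate $\ZZ^n$, so the preimage contains grids $w_0+\sum_{j=1}^n\{0,\ldots,d\}w_j$ with independent $w_j$ and arbitrarily large $d$.

\begin{definition}
A vector $e$ of a unimodular sublattice $W\subset H$ is {\em good in $W$} if $[e,W\cap e^\perp]$ is dense in $\RR$, that is, has rank at least two. We call $W$ {\em flexible} if it has a good vector.
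\end{definition}
For $e\ne0$, the space $(W\cap e^\perp)\otimes\QQ$ is spanned by the vectors $\langle e,u\rangle u'-\langle e,u'\rangle u$, with $u,u'$ in a basis of $W$. So by (G1) a generic vector of a flexible lattice is good. If $e$ is good in $H$, then $\rk\chi(e^\perp)\ge3$.

\begin{lm}\label{lm:flex}
Let $g\ge3$, and let $H=V_1\oplus\ldots\oplus V_g$ be an orthogonal decomposition into unimodular summands of non-zero area. Let $e\in V_1$ be primitive, with $\rk\chi(e^\perp)\ge3$. After at most one shear, which changes two summands, keeps $e\in V_1$ and preserves the signs of the areas, $V_1^\perp$ is flexible.

If $\deg\chi=\infty$, such an $e$ exists for every such decomposition, and $H$ is flexible.
\end{lm}
\begin{proof}
Call two lattices in $\CC$ {\em parallel} if their non-zero vectors span the same real lines. Parallel lattices with a common non-zero vector are commensurable. Put $\Lambda_i=\chi(V_i)$. If $\Lambda_i$ and $\Lambda_j$ are not parallel for some $i,j\ge2$, then, up to swapping them, $[w,\cdot]$ is injective on $V_j$ for some $w\in V_i$. This $w$ is good in $V_1^\perp$.

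Suppose then that $\Lambda_2,\ldots,\Lambda_g$ are parallel. If $\chi(e)$ lay in every $\QQ\Lambda_i$, $i\ge2$, these lattices would be commensurable and $\chi(e^\perp)$ would have rank two. So we may assume $\chi(e)\notin\QQ\Lambda_2$. Choose a symplectic basis $v,v'$ of $V_2$ with $|[e,v]|$ smaller than all $|A(V_i)|$. The shear by $v$ replaces $\Lambda_2$ by $\ZZ\chi(v)+\ZZ(\chi(v')+\chi(e))$. This lattice shares a vector with $\Lambda_2$ and is not commensurable with it. Hence it is not parallel to $\Lambda_3$, and the first case applies.

If $\rk\chi(H)\ge3$, one of the two vectors of a basis of $V_1$ can be taken as $e$. Decompositions with non-zero areas exist because $\Gamma$ is Zariski dense in $\Sp(2g,\RR)$. So $H$ is flexible.
\end{proof}

\begin{lm}\label{lm:generic}
If $g\ge3$ and $e$ is primitive and good in $H$, then $W_v$ is flexible for generic $v\in W$.
\end{lm}
\begin{proof}
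Choose $u_1,u_2\in W$ with $\langle u_1,u_2\rangle\ne0$ and with $[e,u_1],[e,u_2]$ independent over $\QQ$. Choose $w,v_1\in W$ orthogonal to both, with $\langle v_1,w\rangle\ne0$. For $v=nv_1$ the two numbers
$$
[j_vw,j_vu_i]=[w,u_i]+n\langle v_1,w\rangle[e,u_i]
$$
are independent over $\QQ$ when $n$ is large. By (G1) the numbers $[j_vw,j_vu_i]$ are independent for generic $v$, and then $j_vw$ is good in $W_v$.
\end{proof}

\begin{prop}\label{prop:connect}
Let $H$ be flexible, of positive area. Then every good vector lies in a summand of some splitting, and all splittings are equivalent.
\end{prop}
\begin{proof}
We use induction on $g\ge2$. Let $e$ be good, and without loss of generality primitive. By (G2) there is a generic $v$ with $0<A(V_v)<A(H)$. If $g=2$, then $\{V_v,W_v\}$ is a splitting. If $g\ge3$, then $W_v$ has a splitting by lemma \ref{lm:generic} and induction. This proves the first statement. The second is trivial for $g=2$. For $g\ge3$ it follows from the next two steps, applied to a generic primitive $e$.

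\smallskip
{\em Step 1: if $e$ is primitive and good, any two splittings with $e$ in a summand are equivalent.} Let these summands be $V_v$ and $V_{v'}$. By lemma \ref{lm:flex} we may assume that $W_v$ and $W_{v'}$ are flexible. By (G2) and lemma \ref{lm:generic} there is $v''\in W$ such that
$$
0<A(V_{v''})<\min\bigl(A(V_v),A(V_{v'})\bigr),
$$
the lattice $W_{v''}$ is flexible, $j_v(v''-v)$ is good in $W_v$, and $j_{v'}(v''-v')$ is good in $W_{v'}$.

By induction applied to $W_v$, the first splitting is equivalent to one that contains $V_v$ and has $j_v(v''-v)$ in a summand $V_2$. The shear by this vector replaces $V_v$ by $V_{v''}$ and increases the area of $V_2$, so it is a move. In the same way the second splitting is equivalent to one containing $V_{v''}$. These two are equivalent by induction applied to $W_{v''}$.

\smallskip
{\em Step 2: given a splitting, for generic $e$ it is equivalent to a splitting with $e$ in a summand.} By lemma \ref{lm:flex} we may assume that $W=V_1^\perp$ is flexible. Write $e=e_1+e_2$, with $e_1\in V_1$ and $e_2\in W$. For generic $e$, the vector $e_2$ is good in $W$, the number $\delta:=[e,e_1]=[e_2,e_1]$ is non-zero, and $[e,W\cap e_2^\perp]$ has rank at least two. The last condition is generic by (G1), as it holds when $e_1=0$ and $e_2$ is good.

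Write $e_2=m_2e_2'$ with $e_2'$ primitive, and fix $f_1\in V_1$ with $m_1:=\langle e_1,f_1\rangle\ne0$. The vectors $f_2\in W$ with $\langle e_2',f_2\rangle=1$ form a coset of $W\cap e_2^\perp$. By (G2) we can choose $f_2$ generic in this coset, subject to $0<[e_2',f_2]<A(W)$. As in the proof of the first statement, $V_2:=\ZZ e_2'+\ZZ f_2$ is then a summand of a splitting of $W$, which by induction we can reach by moves.

The vectors $e_1$ and $m_2f_1-m_1f_2$ of $V_1\oplus V_2$ are orthogonal to $e$. As $f_2$ varies, $[e,m_2f_1-m_1f_2]$ runs over a coset of a group of rank at least two, so for generic $f_2$ it does not lie in $\QQ\delta$. Hence $e$ is good in $V_1\oplus V_2$. By the first statement for $g=2$, one more move puts $e$ in a summand.
\end{proof}

\section{The leaves and their closures}
\begin{proof}[Proof of main theorem \ref{thm:main}]
By lemma \ref{lm:end} and corollary \ref{cor:comp}, $\calF_\chi$ is non-empty if and only if $\chi$ has a splitting, and its components have dimension $g-1$. By proposition \ref{prop:move}, the equivalence classes of splittings map onto the set of components.

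If $\deg\chi=\infty$, then $\calF_\chi$ is non-empty and irreducible. For $g=2$ this is proposition \ref{prop:two}, and for $g\ge3$ it follows from lemma \ref{lm:flex} and proposition \ref{prop:connect}.

If $\deg\chi<\infty$, then by lemma \ref{lm:lattice} the fiber is non-empty exactly when $\deg\chi\ge g$, and the stabilizer of $\chi$ permutes its components transitively. Each component therefore maps onto $\calS_\chi$. By the first statement of the same lemma, $\calK_{g,N}^\tau$ is a single locus $\calS_\chi$.
\end{proof}

\begin{rem}
For $\deg\chi=\infty$, or for $g=2$, we have shown that $\calF_\chi$ itself is irreducible. For finite degree and $g\ge3$ we prove irreducibility in $\calM_{g,1}$ only, and do not compute the monodromy group of the leaf.
\end{rem}

\begin{proof}[Proof of corollary \ref{cor:severi}]
On the normalization of a spectral curve, $dz$ is holomorphic, $dk$ has a single double pole $p$, and their periods are conjugate. So with any marking $(C,p)\in\calF_\chi$, where $\chi$ is given by the periods of $dz$. The lattice $\Lambda'=\chi(H)$ has index $d=N/\deg\chi$ in $\Lambda$.

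Conversely, on any curve of such an $\calF_\chi$ we can integrate the differentials representing $\chi$ and $\overline\chi$. This gives a map $C\to S$ with $z(p)=0$, unique up to adding a constant to $k$. It meets the section at infinity once and transversally, so it is birational onto a spectral curve.

By lemma \ref{lm:lattice} and the proof of theorem \ref{thm:main}, the spectral curves with given $\Lambda'$ thus exist exactly when $d\mid N$ and $N/d\ge g$. They form the image of an irreducible space $L\times\CC$ of dimension $g$ under a holomorphic map with countable fibers. Over a dense open subset of each component the spectral curves have a simultaneous normalization, and $\Lambda'$ is constant there. So different lattices give different components.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:closure}]
At a regular point, the implicit function theorem applied to \eqref{eq} with $\chi$ as a parameter gives a local section of $\Per$. Regular points are dense in every fiber, so $\Per$ is open. By theorem \ref{thm:main}, the preimage of a leaf in $\calT$ is $\Per^{-1}(\Gamma\chi)$. Its closure is therefore $\Per^{-1}(\overline{\Gamma\chi})$.

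The space $\calP$ is the quotient of the set $\{A=1\}$ by the circle, so it suffices to know the orbit closures in that set. They were derived from Ratner's theorem in \cite{kap} and \cite[Appendix I]{cdf}, and are as follows.
\begin{itemize}
\item If $\chi(H)$ is a lattice, the orbit is closed.
\item If $\overline{\chi(H)}=\RR+ic\ZZ$ with $c>0$, the closure consists of the $\chi'$ of area one with $\Im\chi'(H)=c\ZZ$.
\item If $\chi(H)$ is dense, the orbit is dense, unless $g=2$ and $\chi$ is an eigenform for real multiplication by a quadratic order. In that case the closure consists of all eigenforms of area one for that order.
\end{itemize}
These give the three cases of the theorem. For the second, note that the periods of $\Phi$ are $\pm\Im\chi/c$, and that $\|\Phi\|=1/c$.

If $r<2$, the closure contains uncountably many leaves, each of dimension $g-1$. So the leaf is neither closed nor algebraic. The loci $\calK_{g,N}^\tau$ are algebraic by \cite{grkr}.

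Finally, $\{A=1\}=\Sp(2g,\RR)/\Sp(2g-2,\RR)$, so $\Gamma$ acts ergodically on it by Moore's theorem \cite{moore}. By theorem \ref{thm:main}, a Borel union of leaves lifts to the preimage under $\Per$ of a measurable $\Gamma$-invariant set. Since $\Per$ is a submersion almost everywhere, preimages of null sets are null.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:sing}]
By corollary \ref{cor:comp}, the equations \eqref{eq} define a local complete intersection that is generically smooth. It is therefore reduced, and its tangent spaces can be computed from these equations. They say that $\chi$ pairs to zero with all $\alpha\in H^0(K_C)$, and that $\overline\chi$ pairs to zero with all $\alpha'\in H^0(K_C-p)$.

Represent a tangent vector to $\calT$ by a Beltrami differential $\nu$ supported away from $p$. The derivative of a family of holomorphic differentials $\alpha$ is a closed form with $(0,1)$-part $\nu\alpha$. The same holds for $\alpha'$, whose derivative is moreover holomorphic near $p$ and vanishes at $p$. By the bilinear relations, the derivatives of the two pairings are non-zero constant multiples of $\int\nu\omega\alpha$ and $\int\nu\eta\alpha'$; the vanishing at $p$ removes the residue term. The differentials of the equations thus span the image of
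$$
H^0(K_C)\oplus H^0(K_C-p)\to H^0(2K_C+p),\qquad(\alpha,\alpha')\mapsto\omega\alpha+\eta\alpha'.
$$
By \eqref{bergman} we have $\omega(p)\ne0$, and $D$ is the divisor of common zeroes of $\omega$ and $\eta$. The kernel of this map therefore consists of the pairs $(-s\eta,s\omega)$ with $s\in H^0(D-2p)$. This gives the dimension formula.

For the curve $\mu^2=\lambda^{2g+1}+1$, the differentials $\lambda^jd\lambda/\mu$ with $0\le j\le g$ form a basis of $H^0(K_C+2p)$. The automorphism that multiplies $\lambda$ by $e^{2\pi i/(2g+1)}$ fixes $p$ and acts on this basis with distinct eigenvalues. It preserves the lines $\CC\omega$ and $\CC\eta$, so each is spanned by a basis element. Since $\eta$ has a pole at $p$, and $\omega$ is holomorphic and non-zero there, they are proportional to $\lambda^gd\lambda/\mu$ and $\lambda^{g-1}d\lambda/\mu$, respectively. Thus $D$ is the divisor of zeroes of $\lambda^{g-1}$, and $h^0(D-2p)=h^0((2g-4)p)=g-1$.
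\end{proof}

\end{document}
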